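\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,thmtools,thm-restate,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\setlist{topsep=2pt,itemsep=0pt,parsep=0pt}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\cw}{\mathsf{cw}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\title{Recognising graphs of clique-width at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\leq 5$, we decide in almost linear time whether a graph has clique-width at most~$k$, and we find a $k$-expression in polynomial time if there is one. Polynomial-time recognition was known for $k\leq 3$, and the case $k=4$ had been open since 2000.

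The proof describes what can prevent vertices that have become twins from receiving the same label. If this happens repeatedly, both a large half-graph and a large anti-matching appear. As a consequence, our algorithm works for every fixed $k$ on graphs that exclude one of these two patterns, such as interval graphs.
\end{abstract}

\section{Introduction}

Clique-width \cite{CER,CO} carries a large part of the algorithmic theory of treewidth over to dense graphs. A graph has clique-width at most $k$ if it can be assembled using $k$ labels, where vertices with the same label are treated alike in all later operations. Given such a \emph{$k$-expression}, every property definable in monadic second-order logic with quantification over vertex sets can be tested in linear time \cite{CMR}.

For every fixed $k$, the graphs of treewidth at most $k$ and the graphs of rankwidth at most $k$ can be recognised in polynomial time \cite{Bod,HO}. Much less is known for clique-width. The graphs of clique-width at most $2$ are the cographs \cite{CO}, and in 2000 Corneil, Habib, Lanlignel, Reed, and Rotics \cite{CHLRR} solved the case $k=3$. Whether graphs of clique-width at most $4$ can be recognised in polynomial time has been open since then, see for example \cite{CHLRR,HS,DJP}. If $k$ is part of the input, the problem is NP-complete by a theorem of Fellows, Rosamond, Rotics, and Szeider \cite{FRRS}, and Bonnet \cite{Bonnet} recently showed that approximation within any constant factor is NP-hard. Applications therefore rely on the approach of Oum and Seymour \cite{OS}, which passes through rankwidth and may use exponentially many labels in $k$.

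\paragraph{Our results.}
We solve the recognition problem for $k=4$ and $k=5$. We also solve it for every fixed $k$ on graphs without a large half-graph and on graphs without a large anti-matching. We make no claim about general graphs when $k\geq 6$. The constants in our running times come from Ramsey's theorem and are very large.

\subsection{Twins in expressions}

Throughout, $n$ and $m$ denote the numbers of vertices and edges of the input graph $G$, and $\cw(G)$ denotes its clique-width.

\paragraph{Few labels.}
The strongest earlier result on general graphs is the following.

\begin{theorem}[Corneil, Habib, Lanlignel, Reed, Rotics, 2000 \cite{CHLRR}]
One can decide in time $\mathcal{O}(n^2m)$ whether $\cw(G)\leq 3$.
\end{theorem}

Our main theorem adds the next two cases and also lowers the running time for $k=3$.

\begin{restatable}{theorem}{mainfive}\label{thm:five}
For every $k\leq 5$, one can decide in time $\mathcal{O}(n^{1+o(1)}+m)$ whether a graph $G$ satisfies $\cw(G)\leq k$. If it does, a $k$-expression for $G$ can be found in polynomial time.
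\end{restatable}

\paragraph{Excluded coupled pairs.}
For arbitrary fixed $k$, an exact algorithm is known on sparse graphs.

\begin{theorem}[Espelage, Gurski, Wanke, 2003 \cite{EGW}]
For all fixed $k$ and $w$, one can decide in linear time whether a graph $G$ of treewidth at most $w$ satisfies $\cw(G)\leq k$.
\end{theorem}

Let $\{x_1,\dots,x_t\}$ and $\{y_1,\dots,y_t\}$ be disjoint sets of vertices. Adapting the terminology of \cite{GHW}, we say that they form a \emph{coupled half-graph of order $t$} if $x_iy_j$ is an edge exactly when $i\leq j$, and a \emph{coupled anti-matching of order $t$} if $x_iy_j$ is an edge exactly when $i\neq j$. The edges inside the two sets are arbitrary.

\begin{restatable}{theorem}{maincoupled}\label{thm:coupled}
Let $k$ and $t$ be positive integers. For graphs $G$ that have no coupled half-graph of order $t$, or have no coupled anti-matching of order $t$, one can decide in time $\mathcal{O}_{k,t}(n^{1+o(1)}+m)$ whether $\cw(G)\leq k$. If so, a $k$-expression for $G$ can be found in polynomial time for fixed $k$ and $t$.
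\end{restatable}

Both patterns contain large complete bipartite subgraphs, so Theorem~\ref{thm:coupled} applies to every class of bounded treewidth. It also applies to many dense classes. The classes excluding a coupled half-graph are known as the edge-stable classes. Interval graphs have no coupled anti-matching of order $3$: otherwise we may assume that $x_1$ lies to the left of $y_1$, that $x_2$ lies to the left of $y_2$, and that $x_1$ ends no later than $x_2$, and then $x_1$ misses $y_2$.

\paragraph{The method.}
Our method has parallels with the approach of Gollin, Hatzel, and Wiederrecht \cite{GHW} to clique-sparse graphs. They identify twins, solve a problem in the quotient, and lift the solution back. They control the quotient by the \emph{diversity} of a set, that is, the number of ways in which it is seen from outside. Using a theorem of Ding, Oporowski, Oxley, and Vertigan \cite{DOOV}, they also show that large diversity is witnessed by coupled pairs. We use none of their theorems, but we work with similar notions inside an expression, with twins taken relative to the part of the graph that has been built so far.

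The difficulty is that two label classes which look alike from outside cannot always be merged, since a later join also acts on pairs of vertices that are already present. In Section~\ref{sec:twins} we merge such classes wherever possible and describe the obstructions that remain. They use up labels, which leads to Theorem~\ref{thm:five}, and they produce coupled pairs, which leads to Theorem~\ref{thm:coupled}. In Section~\ref{sec:sort} we deduce that, in both settings, an expression can be rearranged to alternate only boundedly often between the two sides of a cut of bounded diversity. In Section~\ref{sec:algorithm} we form a quotient of bounded size of such an expression, and use it to replace one side of the cut by a small representative.

Bounding the number of alternations is an established technique for other width parameters. It goes back to Bodlaender and Kloks \cite{BK} and was isolated as a \emph{dealternation lemma} by Boja\'nczyk and Pilipczuk \cite{BP}. Versions for rankwidth appear in \cite{JKO,KS}, and \cite{EGW} uses a normal form for expressions relative to a tree-decomposition. Replacing subgraphs by equivalent representatives is also classical \cite{FL,ACPS}.

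\section{Preliminaries}

Graphs are finite, simple, and non-empty, and $[k]=\{1,\dots,k\}$. Two sets of vertices are \emph{complete} to each other if every vertex of one is adjacent to every vertex of the other, and \emph{anticomplete} if there is no edge between them. No non-empty set is complete to itself. For $A\subseteq V(G)$, two vertices of $A$ are \emph{$A$-twins} if they have the same neighbours outside $A$.

Empty sets are discarded whenever we define a partition. The \emph{trace} of a partition $\cP$ on a set $A$ is $\{K\cap A\mid K\in\cP\}$. We say that $\cP$ \emph{feeds into} a partition $\cP'$, possibly of a larger set, if every class of $\cP$ is contained in a class of $\cP'$.

\paragraph{Expressions and derivations.}
A \emph{$k$-expression} builds a graph with vertex labels in $[k]$ from single vertices by three operations: disjoint union, changing all labels $i$ to $j$, and joining all vertices labelled $i$ to all vertices labelled $j$, where $i\neq j$. The \emph{clique-width} of $G$ is the least $k$ for which $G$ has a $k$-expression.

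A \emph{derivation} of $G$ consists of a rooted binary tree whose leaves are the vertices of $G$ and, for each node $\nu$, a partition $\cP_\nu$ of the set $V_\nu$ of leaves at or below $\nu$. For every inner node $\nu$ with children $\mu$ and $\mu'$ we require the following.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Both $\cP_\mu$ and $\cP_{\mu'}$ feed into $\cP_\nu$.
\item\label{D2} For every edge between $V_\mu$ and $V_{\mu'}$, the classes of $\cP_\nu$ containing its ends are complete to each other.
\end{enumerate}
The \emph{width} of the derivation is $\max_\nu|\cP_\nu|$. The next lemma is a version of the characterisations in \cite{CHMPR,HS}.

\begin{lemma}\label{lem:derivation}
A graph has a $k$-expression if and only if it has a derivation of width at most $k$. Each can be computed from the other in polynomial time.
\end{lemma}

\begin{proof}
Given an expression, take its disjoint unions as inner nodes, and let $\cP_\nu$ consist of the label classes immediately after the union $\nu$. Vertices that share a label continue to do so, which gives \ref{D1}. An edge between the two operands is created by a later join, and this join applies to the entire classes of its ends. This gives \ref{D2}.

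Conversely, we inductively build an expression for $G[V_\nu]$ whose label classes are $\cP_\nu$. In the expressions for the two children, merge labels to obtain the traces of $\cP_\nu$. Then permute the names of the labels throughout each expression, so that both agree with one numbering of $\cP_\nu$. Take the disjoint union and join all pairs of classes that are complete to each other in $G$.
\end{proof}

\begin{observation}\label{obs:twins}
If $\nu$ is the parent of $\mu$, then every class of the trace of $\cP_\nu$ on $V_\mu$ consists of $V_\mu$-twins. In particular, so does every class of $\cP_\mu$.
\end{observation}

\begin{proof}
For an edge $uv$ with $u\in V_\mu$ and $v\notin V_\mu$, apply \ref{D2} at the lowest common ancestor of $u$ and $v$, and use \ref{D1}.
\end{proof}

For a non-empty set $U\subseteq V_\nu$, we \emph{restrict} the subtree at $\nu$ to $U$ by deleting the nodes with no leaf in $U$, suppressing the nodes with one child, and taking traces on $U$. The result is a derivation of $G[U]$ of no larger width, and its root partition feeds into $\cP_\nu$.

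\paragraph{Cuts and turns.}
A \emph{cut} is a partition $(X,Y)$ of $V(G)$ into two non-empty \emph{sides}. Its \emph{diversity} is the number of classes of $X$-twins plus the number of classes of $Y$-twins. A set of vertices is \emph{mixed} if it meets both sides, and a node $\nu$ of a derivation is \emph{mixed} if $V_\nu$ is. A mixed node is
\begin{itemize}
\item a \emph{fork} if both its children are mixed, and a \emph{base} if neither is,
\item an \emph{$X$-node} if one child is mixed and the leaves of the other lie in $X$, and
\item a \emph{$Y$-node} if one child is mixed and the leaves of the other lie in $Y$.
\end{itemize}
A \emph{switch} is an $X$-node whose mixed child is a $Y$-node, or a $Y$-node whose mixed child is an $X$-node. Forks and switches are called \emph{turns}.

\section{Stretches, bundles, and anchors}

Until the end of Section~\ref{sec:sort}, we consider a graph $G$, a cut $(X,Y)$ of diversity at most $d$, and a derivation of width at most $k$. We first show that a path with many turns has a part on which the labels behave regularly.

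Let $\nu_0,\dots,\nu_c$ be mixed nodes such that $\nu_i$ is the parent of $\nu_{i-1}$ for all $i\in[c]$. We write $A_i\coloneqq V_{\nu_i}$, $\cP_i\coloneqq\cP_{\nu_i}$, and $S_i\coloneqq A_i\setminus A_{i-1}$. The subtree with leaf set $S_i$ is the \emph{side subtree} at $i$. For $i<c$, let $\cQ_i$ be the trace of $\cP_{i+1}$ on $A_i$. Then $\cP_i$ feeds into $\cQ_i$, and the classes of both consist of $A_i$-twins.

A \emph{stretch of order $N$} is such a path together with \emph{checkpoints} $0=c_0<\dots<c_N=c$, a set $O\subseteq A_0$, and a partition of $A_c$ into \emph{bundles}, with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For every $i$, each class of $\cP_i$ lies in a bundle, and each bundle $Z$ contains exactly one class $Z_i$ of $\cP_i$ that meets $O$.
\item\label{S2} For every bundle $Z$, all vertices of $Z\cap X$ have the same neighbours in $Y\setminus O$, and all vertices of $Z\cap Y$ have the same neighbours in $X\setminus O$.
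\item\label{S3} For every bundle $Z$, each side that meets $Z\setminus O$ also meets $Z_0\setminus O$.
\item\label{S4} For all bundles $Z$ and $Z'$, if $Z_i$ is complete to $Z'_i$ for some $i$, then $Z$ is complete to $Z'$.
\item\label{S5} For every $s\in[N]$, each class of $\cP_{c_s}$ that meets $A_{c_{s-1}}$ also meets $O$.
\item\label{S6} For every $s\in[N]$, at least four of the nodes $\nu_i$ with $c_{s-1}<i\leq c_s$ are turns.
\end{enumerate}
A class of $\cP_i$ or $\cQ_i$ is an \emph{anchor} if it meets $O$, and \emph{loose} otherwise. We write $a$ for the number of bundles, so each of these partitions has exactly $a$ anchors. A vertex that lies in an anchor stays in one. By \ref{S5}, every vertex present at one checkpoint lies in an anchor at the next.

\begin{lemma}\label{lem:stretch}
There is a computable function $h$ such that, if some path from the root to a leaf contains more than $h(k,d,N)$ turns, then there is a stretch of order $N$.
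\end{lemma}

\begin{proof}
Select every fourth turn on the path. For each selected node $\nu$, fix a map $\lambda_\nu\colon V_\nu\to[k]$ whose non-empty fibres are the classes of $\cP_\nu$. Let $\gamma(v)$ be the class of $X$-twins or $Y$-twins containing $v$. For selected nodes $\mu$ below $\nu$, colour the pair $\{\mu,\nu\}$ by
\begin{itemize}
\item the map $\varphi\colon\lambda_\mu(V_\mu)\to[k]$ with $\lambda_\nu=\varphi\circ\lambda_\mu$ on $V_\mu$,
\item the set $\Phi=\{(\lambda_\nu(v),\gamma(v))\mid v\in V_\nu\setminus V_\mu\}$, and
\item the set $\Gamma$ of pairs of labels whose classes in $\cP_\nu$ are complete to each other.
\end{itemize}
The number of colours is bounded in terms of $k$ and $d$. If $h$ is large enough, Ramsey's theorem gives selected nodes $\mu_0,\dots,\mu_{N+4}$, in upward order, all pairs of which have the same colour $(\varphi,\Phi,\Gamma)$. We abbreviate $V_{\mu_s}$ and $\lambda_{\mu_s}$ to $V_s$ and $\lambda_s$.

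Take the path from $\mu_2$ to $\mu_{N+2}$, with checkpoints at $\mu_2,\dots,\mu_{N+2}$, and let $O\coloneqq V_0$. For each $\alpha$ in the image of $\varphi$ we take the bundle $Z^\alpha\coloneqq\{v\in V_{N+2}\mid\lambda_{N+3}(v)=\alpha\}$. The set $Z^\alpha\cap O$ is non-empty, and its vertices have label $\alpha$ at every $\mu_s$ with $s\geq1$. This gives \ref{S1}, and shows that at each checkpoint the anchor in $Z^\alpha$ is the class labelled $\alpha$. Now \ref{S5} follows from the definition of $\varphi$. Property \ref{S4} holds because $Z_0\subseteq Z_i$ and $\Gamma$ is the same at $\mu_2$ and $\mu_{N+3}$. Property \ref{S6} holds by the selection.

For \ref{S2}, the vertices of a bundle have the same neighbours outside $V_{N+3}$. By the definition of $\Phi$, for every $v\in V_{N+3}\setminus O$ there is a vertex $v'\in V_{N+4}\setminus V_{N+3}$ with $\gamma(v')=\gamma(v)$, and $v$ and $v'$ have the same neighbours on the other side.

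For \ref{S3}, let $v\in Z^\alpha\setminus O$. There is a vertex $v'\in V_1\setminus O$ with $\lambda_1(v')=\lambda_{N+2}(v)$ and $\gamma(v')=\gamma(v)$. It lies on the same side as $v$, and $\lambda_2(v')=\varphi(\lambda_{N+2}(v))=\alpha$.
\end{proof}

Fix a stretch. A bundle $Z$ \emph{absorbs} a vertex $z$ if $z\in S_j\cap Z_j$ for some $j\in[c]$, that is, if $z$ enters the anchor at the moment it is added. We call $Z$ \emph{two-sided} if $Z\setminus O$ is mixed. For such a bundle, let $D(Z)$ be the set of vertices $v\notin O$ that have a neighbour in $Z\setminus O$ on the side opposite to $v$. By \ref{S2}, such a vertex is adjacent to all vertices of $Z\setminus O$ on the opposite side.

\begin{lemma}\label{lem:default}
Let $Z$ be a two-sided bundle.
\begin{enumerate}[label=(\arabic*)]
\item\label{def1} Let $K\subseteq Z\cap A_i$ be a set of $A_i$-twins such that $K\setminus O$ is mixed. Then every vertex of $K$ has neighbourhood $D(Z)\setminus A_i$ outside $A_i$. This applies in particular to $K=Z_i$.
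\item\label{def2} If $Z$ absorbs a vertex of $X$, then every bundle that meets $D(Z)\cap Y$ is complete to $Z$. The same holds with $X$ and $Y$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{def1}, let $v\notin A_i$ and choose $u\in K\setminus O$ on the side opposite to $v$. Then $v$ is adjacent to the vertices of $K$ if and only if it is adjacent to $u$, which is equivalent to $v\in D(Z)$. The set $Z_i\setminus O$ is mixed by \ref{S3}.

For \ref{def2}, let $z\in S_j\cap Z_j\cap X$, and let $v\in D(Z)\cap Y$ lie in a bundle $Z'$. Then $z$ is adjacent to $v$. By \ref{S3} and \ref{S2}, it also has a neighbour in $Z'_0$. Hence $Z_j$ is complete to $Z'_j$ by \ref{D2}, and \ref{S4} applies.
\end{proof}

\section{Identifying twins along a stretch}\label{sec:twins}

Let $0\leq i<c_{N-1}$ and let $Z$ be a bundle. A set $L\subseteq(Z\cap A_i)\setminus O$ is \emph{parallel at $i$} if $L\cup Z_i$ consists of $A_i$-twins. To \emph{move $L$ after $i$} means to replace, in every $\cP_j$ with $i<j\leq c$, the anchor $Z_j$ by $Z_j\cup L$ and every other class $K$ by $K\setminus L$. This does not increase the number of classes, and by \ref{S5} it does not change $\cP_c$.

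An \emph{obstruction} for $(L,i)$ is a triple $(j,z,E)$ such that $i<j\leq c$, $z\in S_j\cap Z_j$, and $E$ is a class of $\cP_j$ that contains a neighbour of $z$ in $A_{j-1}$ and is not complete to $L$.

\begin{lemma}\label{lem:move}
Let $L$ be parallel at $i$, and suppose that $(L,i)$ has no obstruction. After moving $L$ after $i$, conditions \ref{D1} and \ref{D2} still hold, except that $\cP_i$ need not feed into the new $\cP_{i+1}$. It does so if $L$ is a class of $\cP_i$.
\end{lemma}

\begin{proof}
The claims about \ref{D1} are immediate, as $L$ is disjoint from every $S_j$ with $j>i$. For \ref{D2}, let $j>i$ and let $uv$ be an edge with $u\in A_{j-1}$ and $v\in S_j$.

Suppose that $u\in Z_j\cup L$. If $u\in Z_j$, then $v$ is complete to $Z_i$ by \ref{D2}. So in either case $v$ has a neighbour in $Z_i\cup L$, and hence is complete to this set of $A_i$-twins. By \ref{D2}, the old class of $v$ is complete to $Z_j\cup L$. In particular, the move does not change it.

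Suppose that $u\notin Z_j\cup L$ and $v\in Z_j$. The class of $u$ is complete to $Z_j$ by \ref{D2}, and to $L$ because there is no obstruction. In the remaining case, the classes of $u$ and $v$ can only shrink.
\end{proof}

We call the stretch \emph{tidy} if $(L,i)$ has an obstruction whenever $i<c_{N-1}$ and $L$ is a class of $\cP_i$ that is parallel at $i$ and lies in a loose class of $\cP_{i+1}$. If some $(L,i)$ violates this, we move $L$ after $i$. This keeps the tree and preserves \ref{S1}--\ref{S6}. It also decreases the number of pairs $(v,j)$ such that $v$ lies in a loose class of $\cP_j$. So at most $|V(G)|^2$ moves make any stretch tidy.

Obstructions in two-sided bundles turn out to involve only one side of the cut.

\begin{lemma}\label{lem:obstruction}
Let $Z$ be a two-sided bundle, let $L\subseteq Z$ be parallel at $i$, and let $(j,z,E)$ be an obstruction for $(L,i)$ with $z\in X$. Let $Z'$ be the bundle containing $E$. Then
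\begin{enumerate}[label=(\arabic*)]
\item $E$ is loose and $E\subseteq D(Z)\cap X$,
\item $Z'$ is distinct from $Z$ and not complete to $Z$,
\item $Z$ absorbs no vertex of $Y$, and
\item some vertex of $E\cap A_i$ is non-adjacent to some vertex of $L\cap X$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $E$ is not complete to $L$, the bundle $Z'$ is not complete to $Z$. On the other hand, $E$ is complete to $Z_j$ by \ref{D2}. So $E$ is loose by \ref{S4}, and $E\subseteq D(Z)$ because $Z_j\setminus O$ is mixed. Since $Z$ absorbs $z\in X$, Lemma~\ref{lem:default}\ref{def2} gives $E\subseteq X$. The same lemma with the sides exchanged gives (3).

The vertex $z$ has no neighbour in $Z_0$, since otherwise $Z_j$ would be complete to itself. Thus $z\notin D(Z)$, and by \ref{S2} no vertex of $Z\cap X$ lies in $D(Z)$. Hence $Z'\neq Z$.

Finally, let $e\in E$ and $x\in L$ be non-adjacent. As $e$ is complete to $Z_i$ and $L$ is parallel at $i$, we have $e\in A_i$. As $e\in D(Z)\cap X$, it is adjacent to every vertex of $L\cap Y$. So $x\in X$.
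\end{proof}

The next lemma is the core of the paper. It describes the mixed loose classes that survive tidying.

\begin{lemma}\label{lem:survivor}
In a tidy stretch, let $c_1\leq i<c_{N-1}$, let $L$ be a mixed loose class of $\cQ_i$, and let $Z$ be its bundle. Then the following statements hold, possibly after exchanging $X$ and $Y$.
\begin{enumerate}[label=(\arabic*)]
\item\label{sur1} $Z$ is two-sided, absorbs a vertex of $X$, and absorbs no vertex of $Y$.
\item\label{sur2} Some loose class of $\cQ_i$ is contained in $X$.
\item\label{sur3} There are $b\leq i$, a class $M\subseteq L$ of $\cP_b$ that is parallel at $b$, and an obstruction $(j,z,E)$ for $(M,b)$ such that the bundle $Z'$ containing $E$ satisfies $\emptyset\neq Z'\setminus O\subseteq X$, and $Z'_b$ is complete to $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $Z$ is two-sided, and $L$ is parallel at $i$ by Lemma~\ref{lem:default}\ref{def1}. Choose a class of $\cP_i$ inside $L$. By tidiness it has an obstruction, and by symmetry we may assume that the absorbed vertex of this obstruction lies in $X$. Lemma~\ref{lem:obstruction} gives \ref{sur1}. It also gives a loose class $E\subseteq X$ of some $\cP_j$ with $j>i$ that meets $A_i$. This class contains a class of $\cQ_i$, which proves \ref{sur2}.

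By \ref{sur1}, Lemma~\ref{lem:obstruction} applies to all obstructions for subsets of $Z$. Together with tidiness, this shows the following for all $0\leq b\leq i$.
\begin{equation}\label{eq:star}\tag{$\ast$}
\text{Every class of $\cP_b$ inside $L$ that is parallel at $b$ has an obstruction and meets $X$.}
\end{equation}
In particular, a class of $\cP_i$ inside $L$ that meets $Y$ is mixed. Let $b$ be minimum such that some class $M\subseteq L$ of $\cP_b$ is mixed. We have $b\geq1$, as $L\cap A_0=\emptyset$ by \ref{S5}. The class $M$ is parallel at $b$ by Lemma~\ref{lem:default}\ref{def1}.

Let $y\in M\cap Y$. We claim that $y\in S_b$. Otherwise, let $M'$ be its class in $\cP_{b-1}$. Then $M'\subseteq M\cap Y$ by the choice of $b$. Outside $A_b$, the neighbourhood of $y$ is $D(Z)\setminus A_b$. A neighbour of $y$ in $S_b$ is complete to $M$ by \ref{D2}, and so lies in $D(Z)$. Conversely, a vertex of $D(Z)\cap S_b$ is adjacent to $y$: this holds by definition if it lies in $X$, and by Lemma~\ref{lem:default}\ref{def2} if it lies in $Y$. So the neighbourhood of $y$ outside $A_{b-1}$ is $D(Z)\setminus A_{b-1}$. Hence $M'$ is parallel at $b-1$, contrary to \eqref{eq:star}.

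By \eqref{eq:star}, there is an obstruction $(j,z,E)$ for $(M,b)$. Let $Z'$ be the bundle containing $E$. Since $E\subseteq D(Z)\cap X$, the vertex $y$ is complete to $E$. By \ref{S3} and \ref{S2}, it has a neighbour in $Z'_0$. As $y\in S_b$, the class $M$ is complete to $Z'_b$ by \ref{D2}. If $Z'\setminus O$ met $Y$, then $Z'_b\setminus O$ would contain a vertex of $Y$ by \ref{S3}. This vertex is complete to $M\cap X$ and thus lies in $D(Z)$. Then $Z'$ is complete to $Z$ by Lemma~\ref{lem:default}\ref{def2}, contrary to Lemma~\ref{lem:obstruction}. So $E\subseteq Z'\setminus O\subseteq X$.
\end{proof}

We say that $L$ is \emph{led by $X$} if the three statements hold as written, and \emph{led by $Y$} if they hold with the sides exchanged. We draw one consequence for each of our two main theorems.

\begin{corollary}\label{cor:oneside}
If $k\leq5$, then in a tidy stretch all mixed loose classes of the partitions $\cQ_i$ with $c_1\leq i<c_{N-1}$ are led by the same side.
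\end{corollary}

\begin{proof}
If $\cQ_i$ has a mixed loose class, then it has a second loose class by Lemma~\ref{lem:survivor}\ref{sur2}, and so $a\leq3$. If both sides led some class, there would be four distinct bundles: two two-sided ones, absorbing vertices only from $X$ and only from $Y$ respectively, one with $\emptyset\neq Z\setminus O\subseteq X$, and one with $\emptyset\neq Z\setminus O\subseteq Y$.
\end{proof}

\begin{corollary}\label{cor:coupled}
In a tidy stretch, suppose that for at least $4k^2t$ indices $s$ with $2\leq s\leq N-2$, some $\cQ_i$ with $c_s\leq i<c_{s+1}$ has a mixed loose class. Then $G$ has both a coupled half-graph and a coupled anti-matching of order $t$.
\end{corollary}

\begin{proof}
For each such $s$, take $b_s$, $M_s$, and $(j_s,z_s,E_s)$ from Lemma~\ref{lem:survivor}\ref{sur3}. By Lemma~\ref{lem:obstruction}, there are non-adjacent vertices $e_s\in E_s\cap A_{b_s}$ and $x_s\in M_s$. By \ref{D2}, $z_s$ is adjacent to $e_s$. We can choose $t$ of the indices, pairwise differing by at least $4$, such that all $M_s$ lie in one bundle $Z$ and all $E_s$ lie in one bundle $Z'$. These bundles are distinct and not complete to each other.

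We locate these vertices using \ref{S5}. The set $M_s$ avoids $A_{c_{s-1}}$, so $j_s>b_s>c_{s-1}$. As $E_s$ is loose, it follows that $e_s\notin A_{c_{s-2}}$. Moreover, $b_s<c_{s+1}$ gives $M_s\subseteq Z_{c_{s+2}}$ and $e_s\in Z'_{c_{s+2}}$. Since $E_s$ is complete to $Z_{j_s}$ but not to $M_s$, we have $j_s<c_{s+2}$, and so $z_s\in Z_{c_{s+2}}$.

Now let $s<s'$ be two chosen indices. Then $e_{s'}\in D(Z)\setminus A_{c_{s+2}}$, so $e_{s'}$ is adjacent to $x_s$ and $z_s$ by Lemma~\ref{lem:default}\ref{def1}. The vertex $e_s$ lies in $Z'_{b_{s'}}$, so it is adjacent to $x_{s'}$. It is not adjacent to $z_{s'}$, since otherwise $Z$ and $Z'$ would be complete to each other by \ref{D2} and \ref{S4}. Thus the vertices $z_s$ and $e_s$ form a coupled half-graph, and the vertices $x_s$ and $e_s$ form a coupled anti-matching.
\end{proof}

\section{Derivations with a bounded number of turns}\label{sec:sort}

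Consider a stretch and positions $0\leq\ell<r<c_{N-1}$. We say that $(\ell,r)$ can be \emph{sorted} if $G$ has a derivation of width at most $k$ whose tree arises as follows: the nodes $\nu_{\ell+1},\dots,\nu_r$ and their side subtrees are replaced by a path along which first subsets of $X$ and then subsets of $Y$ are added to $A_\ell$, until $A_r$ is reached. We give two sufficient conditions, in terms of the following numbers.
\begin{itemize}
\item Let $p_i$ and $q_i$ count the loose classes of $\cP_i$ that meet $X$ and that meet $Y$, respectively.
\item Let $w_i$ and $f_i$ count the loose classes of $\cQ_i$ that meet $X$ and that avoid $X$, respectively.
\end{itemize}

\begin{lemma}\label{lem:sort}
The pair $(\ell,r)$ can be sorted if
\begin{enumerate}[label=(\arabic*)]
\item\label{sort1} no loose class of $\cP_r$ meets $A_\ell$,
\item\label{sort2} no bundle containing a mixed loose class of $\cQ_\ell$ absorbs a vertex of $Y$, and
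\item\label{sort3} $a+p_i+f_\ell\leq k$ and $a+q_i+w_r\leq k$ whenever $\ell<i\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We add the sets $S_i\cap X$ for $i=\ell+1,\dots,r$, and then the sets $S_i\cap Y$ in the same order. Each set is built by restricting its side subtree. Steps that add the empty set are omitted at the end, which is harmless as feeding into is transitive. Let $\cF$ be the set of loose classes of $\cQ_\ell$ that avoid $X$, and let $F$ be their union.

\emph{The first phase.} Step $i$ produces the set $B_i\coloneqq A_\ell\cup(A_i\cap X)$, with the partition
\[\cP'_i\coloneqq\cF\cup\{(K\cap B_i)\setminus F\mid K\in\cP_i\}.\]
Condition \ref{D1} is clear. Condition \ref{D2} is inherited from $\nu_i$, because $\cP'_i$ feeds into $\cP_i$. If a loose class $K$ of $\cP_i$ avoids $X$, then $K\cap B_i\subseteq F$. Hence $|\cP'_i|\leq a+p_i+f_\ell$. Note that this phase uses only the first inequality in \ref{sort3}.

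For a bundle $Z$, let $Z^X\coloneqq(Z\cap X)\setminus O$ and $U(Z)\coloneqq Z^X\cup((Z\cap A_\ell)\setminus F)$. Independently of the hypotheses of the lemma,
\begin{equation}\label{eq:uniform}\tag{$\dagger$}
\text{every vertex of $Y\setminus A_\ell$ is complete or anticomplete to $U(Z)$.}
\end{equation}
Indeed, if $Z^X=\emptyset$, then $U(Z)$ is an anchor of $\cQ_\ell$, and so consists of $A_\ell$-twins. Otherwise every class of $\cQ_\ell$ inside $U(Z)$ meets $Z^X$, where we use \ref{S3} for the anchor. Then \eqref{eq:uniform} follows from \ref{S2} and Observation~\ref{obs:twins}.

\emph{The second phase.} Let $Y'\coloneqq F\cup(Y\setminus A_\ell)$. Step $i$ produces the set $C_i\coloneqq A_i\cup(A_r\cap X)$, where $C_\ell=B_r$. Its partition $\cP''_i$ has the following classes:
\begin{enumerate}[label=(\alph*)]
\item $K\cap X$ for every loose class $K$ of $\cQ_r$,
\item $K\cap Y'$ for every loose class $K$ of $\cP_i$, and
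\item for every bundle $Z$, the set $Z^*_i$ of all remaining vertices of $Z\cap C_i$.
\end{enumerate}
Thus $|\cP''_i|\leq w_r+q_i+a$, and $Z_i\subseteq Z_i^*\subseteq Z_i\cup U(Z)$.

We check \ref{D1}, starting with the passage from $\cP'_r$ to $\cP''_{\ell+1}$. Each member of $\cF$ lies in a class of type (b). Let $K\in\cP_r$. If $K$ lies in a loose class of $\cQ_r$, then $K\cap B_r\subseteq X$ by \ref{sort1}, and this set lies in a class of type (a). Otherwise $(K\cap B_r)\setminus F$ lies in a class of type (c). Next, $\cP''_i$ feeds into $\cP''_{i+1}$: the classes of type (a) are constant, each class of type (b) passes into one of type (b) or (c), and $Z^*_i\subseteq Z^*_{i+1}$. The partitions $\cP''_i$ and $\cP_i$ have the same trace on $S_i\cap Y$, which takes care of the side subtrees. Finally, \ref{sort1} implies that $Z^*_r$ lies in an anchor of $\cQ_r$, so $\cP''_r$ feeds into $\cP_{r+1}$.

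For \ref{D2}, let $yv$ be an edge with $y\in S_i\cap Y$ and $v\in C_{i-1}$. Let $Z$ and $Z'$ be the bundles of $y$ and $v$, and let $K$ be the class of $y$ in $\cP_i$. Every new class lies in a bundle, so we may assume that $Z$ is not complete to $Z'$.

Suppose first that $v$ lies in a class $K'\cap Y'$ of type (b). Then $v\in A_{i-1}$, so $K$ is complete to $K'$. If $K$ is loose, the new class of $y$ is $K\cap Y'$ and we are done. Otherwise $K=Z_i$ and $Z$ absorbs $y$. Then $Z^*_i\subseteq Z_i\cup Z^X$ by \ref{sort2}. If $Z^X$ is non-empty, it meets $Z_i$ by \ref{S3}, and so it is complete to $K'\cap Y'$ by \ref{S2}. Hence $Z^*_i$ is complete to $K'\cap Y'$.

Now suppose that the class of $v$ has type (a) or (c), so that it is contained in $Z'_i\cup U(Z')$. Then $v\in Z'_i\cap A_{i-1}$ or $v\in U(Z')$. In the latter case, $y$ is complete to $Z'_0$ by \eqref{eq:uniform}. So in both cases $K$ is complete to $Z'_i$. By \ref{S4}, $K$ is loose, and the new class of $y$ is $K\cap Y'$. As $y$ is complete to $Z'_0$, it is complete to $U(Z')$ by \eqref{eq:uniform}. It follows that $K\cap Y'$ is complete to $U(Z')\cap A_\ell$ by \ref{D2} at $\nu_i$, and to the rest of $U(Z')$ by \ref{S2}. So it is complete to the class of $v$.
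\end{proof}

The second condition is needed only for $k=5$. It allows us to carry out the second phase in a single step.

\begin{lemma}\label{lem:batch}
Suppose that every bundle meets $X\setminus O$, that exactly one bundle $Z$ meets $Y\setminus O$, and that $Z$ absorbs no vertex of $Y$. If $f_\ell=f_r=0$ and $|\cQ_r|<k$, then $(\ell,r)$ can be sorted.
\end{lemma}

\begin{proof}
As $a+p_i+f_\ell\leq|\cP_i|\leq k$, we can perform the first phase of the previous proof, with $F=\emptyset$. Let $W\coloneqq(A_r\setminus A_\ell)\cap Y$, so $W\subseteq Z$ and $B_r=A_r\setminus W$. We may assume that $W\neq\emptyset$. We build $W$ by restricting the subtree at $\nu_r$, and add it to $B_r$ with the partition
\[\{K\setminus W\mid K\in\cQ_r\}\cup\{W\}.\]
This partition has at most $k$ classes, and the partitions of both children feed into it. For every bundle $Z'$, the set $U(Z')$ contains $Z'\cap B_r$ and meets $X\setminus O$. By \eqref{eq:uniform} and \ref{S2}, it is complete or anticomplete to $W$. So \ref{D2} holds.

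Since $f_r=0$, every class $K$ of $\cQ_r$ that meets $W$ has $K\setminus O$ mixed. So $W$ is parallel at $r$ by Lemma~\ref{lem:default}\ref{def1}. An obstruction for $(W,r)$ would have its absorbed vertex in $X$, and then $W$ would meet $X$ by Lemma~\ref{lem:obstruction}. Hence we may move $W$ after $r$ by Lemma~\ref{lem:move}. The displayed partition feeds into the new $\cP_{r+1}$.
\end{proof}

We call $G$ \emph{$(k,t)$-admissible} if $k\leq5$, or $G$ has no coupled half-graph of order $t$, or $G$ has no coupled anti-matching of order $t$. We can now prove our structural result.

\begin{theorem}\label{thm:turns}
There is a computable function $g$ with the following property. If $G$ is $(k,t)$-admissible, $\cw(G)\leq k$, and $(X,Y)$ is a cut of diversity at most $d$, then $G$ has a derivation of width at most $k$ with at most $g(k,t,d)$ turns. For fixed $k$, $t$, and $d$, it can be computed in polynomial time from any derivation of width at most $k$.
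\end{theorem}

\begin{proof}
Choose $R$ such that every colouring of the pairs of an $R$-element set with $(k+1)^3$ colours has a monochromatic set of size $4$. Let $N\coloneqq4k^2tR+3$ and $h\coloneqq h(k,d,N)$. Consider a derivation of width at most $k$. If every path from the root to a leaf has at most $h$ turns, then there are at most $2^h$ bases, and hence at most $g\coloneqq h2^h$ turns. Otherwise we construct a derivation of width at most $k$ that has fewer forks, or equally many forks and fewer switches. Each step of the construction takes polynomial time, and it can be repeated at most $|V(G)|^2$ times, so this suffices.

Take a stretch of order $N$ from Lemma~\ref{lem:stretch} and make it tidy. Divide the positions from $c_2$ to $c_{N-1}-1$ into $4k^2t$ ranges of the form $[c_s,c_{s+R})$. By Corollaries~\ref{cor:oneside} and~\ref{cor:coupled}, after possibly exchanging $X$ and $Y$, one of these ranges $I$ satisfies the following.
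\begin{equation}\label{eq:range}\tag{$\ddagger$}
\text{If $i\in I$ and $L$ is a mixed loose class of $\cQ_i$, then $k\leq5$ and $L$ is led by $X$.}
\end{equation}
Colour each pair $b<b'$ of the $R$ checkpoints in $I$ by $(\max p_i,\max q_i,\min w_i)$, where $i$ ranges over $[b,b')$. We obtain checkpoints $b_0<b_1<b_2<b_3$ all pairs of which have the same colour $(p,q,w)$. We claim that some pair $(\ell,r)$ with $\ell\in[b_0,b_1)$ and $r\in[b_2,b_3)$ can be sorted.

\emph{Case 1: $a+q+w\leq k$.} Choose $\ell$ with $p_\ell=p$ and $r$ with $w_r=w$. Each loose class of $\cQ_\ell$ that avoids $X$ contains a loose class of $\cP_\ell$ that avoids $X$. Hence $a+p+f_\ell\leq|\cP_\ell|\leq k$, and condition \ref{sort3} of Lemma~\ref{lem:sort} holds. Conditions \ref{sort1} and \ref{sort2} follow from \ref{S5} and \eqref{eq:range}.

\emph{Case 2: $a+q+w>k$.} Choose $i\in[b_0,b_1)$ with $q_i=q$. At most $k-a-q$ loose classes of $\cP_i$ are contained in $X$, and so the same holds for $\cQ_i$. As $w_i\geq w>k-a-q$, the partition $\cQ_i$ has a mixed loose class. By \eqref{eq:range}, $k\leq5$ and this class is led by $X$. Lemma~\ref{lem:survivor} gives a two-sided bundle $Z$ that absorbs no vertex of $Y$ and a bundle $Z'$ with $\emptyset\neq Z'\setminus O\subseteq X$, so $a\geq2$. It also gives a loose class of $\cQ_i$ inside $X$, so $k-a-q\geq1$. Thus $w\geq2$ and $a<k$.

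There is a position $\ell\in[b_0,b_1)$ with $|\cQ_\ell|<k$. Otherwise $\cP_j=\cQ_j$ for all $j\in[b_0,b_1)$, so the $k$ classes of $\cP_{b_0}$ lie in distinct classes of $\cP_{b_1}$. These are anchors by \ref{S5}, contrary to $a<k$. Likewise, there is a position $r\in[b_2,b_3)$ with $|\cQ_r|<k$. For both $j\in\{\ell,r\}$ we now have
\[4\leq a+w\leq a+w_j+f_j=|\cQ_j|\leq k-1\leq4.\]
Hence $a=2$ and $f_\ell=f_r=0$. So $Z$ and $Z'$ are the only bundles, and Lemma~\ref{lem:batch} applies. This proves the claim.

The mixed nodes created by sorting $(\ell,r)$ are a sequence of $X$-nodes followed by a sequence of $Y$-nodes. If one of $\nu_{\ell+1},\dots,\nu_r$ was a fork, the number of forks decreases. Otherwise it stays the same, and by \ref{S6} at least four switches are removed. New switches can occur only at the first new $X$-node, at the first new $Y$-node, and at $\nu_{r+1}$. So the number of switches decreases.
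\end{proof}

\section{Quotients of derivations and the recognition algorithm}\label{sec:algorithm}

Fix $k$, $t$, and $d$. A \emph{coloured graph} is a graph $H$ in which every vertex has a colour in $[d]$. A \emph{context} is a graph $J$ in which every vertex has a subset of $[d]$ as its colour. We obtain $H\otimes J$ from their disjoint union by joining $x\in V(H)$ to $y\in V(J)$ whenever the colour of $x$ belongs to the colour of $y$. We always equip $H\otimes J$ with the cut $(X,Y)=(V(H),V(J))$, which has diversity at most $d+2^d$. Let $g\coloneqq g(k,t,d+2^d)$.

Consider a derivation of $H\otimes J$. A \emph{run} is a maximal path of $X$-nodes or a maximal path of $Y$-nodes. A node is \emph{special} if it is a fork, a base, a child of a base, or the top node of a run. There is one more base than there are forks, and the lowest node of a run is a switch or the parent of a fork or base. So a derivation with at most $g$ turns has at most $6g+4$ special nodes.

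The \emph{home} of a vertex $v$ is the lowest special node $\nu$ with $v\in V_\nu$. Vertices with the same home lie on the same side. Two vertices belong to the same \emph{cell} if they have the same home $\nu$, the same class in $\cP_\nu$, and the same colour. At its home and at all nodes above it, a cell lies within one class. The \emph{outline} of the derivation records, up to isomorphism,
\begin{itemize}
\item the rooted tree formed by the special nodes under the ancestor relation,
\item the cells, each with its side, home, and colour,
\item for each special node $\nu$, the partition that $\cP_\nu$ induces on the cells in $V_\nu$, and
\item for any two distinct cells, whether they are complete, anticomplete, or neither.
\end{itemize}
Derivations of width at most $k$ with at most $6g+4$ special nodes have only finitely many outlines. We call these outlines \emph{small}.

\begin{lemma}\label{lem:exchange}
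If $H\otimes J$ and $H'\otimes J'$ have derivations $\cD$ and $\cD'$ of width at most $k$ with the same outline, then $H'\otimes J$ has a derivation of width at most $k$.
\end{lemma}

\begin{proof}
Identify the two outlines. We partition $H'\otimes J$ into the cells of $H'$ and the cells of $J$. Any two of these are related as the outline records, since adjacency between the sides is determined by the colours.

We keep the special nodes, with the partitions given by the outline. We copy the runs of $X$-nodes with their side subtrees, and the subtrees at the children of bases on the side $X$, from $\cD'$. In the partitions along these runs, we replace each cell of $J'$ by the corresponding cell of $J$. This is possible because each such cell has its home below the run. Symmetrically, we copy the parts belonging to $Y$ from $\cD$, replacing the cells of $H$ by those of $H'$. The result has width at most $k$ and satisfies \ref{D1}.

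At a fork or base, \ref{D2} depends only on the outline. At a node that is not mixed, nothing has changed. Consider an $X$-node and an edge $xv$, where $x$ lies in its side subtree and $v$ lies below its mixed child. If $v$ lies in a cell of $J$, then in $H'\otimes J'$ the vertex $x$ is complete to the corresponding cell of $J'$, which has the same colour. So in any case, the two classes of $\cD'$ that correspond to the classes of $x$ and $v$ are complete to each other. They remain so after the replacement: pairs inside $H'$ are unaffected, pairs across the cut are determined by colours, and pairs inside $J$ are covered by the outline. The argument for $Y$-nodes is symmetric.
\end{proof}

The \emph{signature} of a coloured graph $H$ consists of two sets. The first contains the small outlines of all derivations of width at most $k$ of graphs $H\otimes J$, over all contexts $J$. The second contains the isomorphism types of the coloured induced subgraphs of $H$ with at most $2t$ vertices. There are finitely many signatures.

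\begin{lemma}\label{lem:signature}
The signature of a coloured graph is computable. If $H$ and $H'$ have the same signature and $H\otimes J$ is $(k,t)$-admissible, then so is $H'\otimes J$, and $\cw(H\otimes J)\leq k$ if and only if $\cw(H'\otimes J)\leq k$.
\end{lemma}

\begin{proof}
Consider a derivation of $H\otimes J$ with a small outline. Select a vertex from every cell of $J$, and a vertex from $V_\mu$ for every child $\mu$ of a special node with $V_\mu\subseteq V(J)$. For any two cells of $J$ that are neither complete nor anticomplete, select the ends of an edge and of a non-edge between them. Restricting the derivation to $V(H)$ and the selected vertices suppresses no special node and preserves the outline. So it suffices to consider contexts whose size is bounded by a computable function of $k$, $t$, and $d$, and the signature can be found by exhaustive search.

Now let $H$ and $H'$ have the same signature. Then $H\otimes J$ and $H'\otimes J$ have the same induced subgraphs on at most $2t$ vertices, so both are admissible. If $\cw(H\otimes J)\leq k$, then Theorem~\ref{thm:turns} gives a derivation with a small outline. This outline also belongs to a derivation of some $H'\otimes J'$, and so $\cw(H'\otimes J)\leq k$ by Lemma~\ref{lem:exchange}. The converse is symmetric.
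\end{proof}

To find the cuts along which we replace subgraphs, we use the following result, together with the fact that the rankwidth of a graph is at most its clique-width \cite{OS}.

\begin{theorem}[Korhonen, Soko\l{}owski, 2024 \cite{KS}]\label{thm:KS}
There is an algorithm that, given a graph $G$ and an integer $k$, in time $\mathcal{O}_k(n^{1+o(1)})+\mathcal{O}(m)$ either determines that the rankwidth of $G$ exceeds $k$ or returns a $(2^{k+1}-1)$-expression for $G$.
\end{theorem}

We prove our two main theorems together.

\mainfive*
\maincoupled*

\begin{proof}[Proof of Theorems~\ref{thm:five} and~\ref{thm:coupled}]
In both settings $G$ is $(k,t)$-admissible, where we take $t=1$ for Theorem~\ref{thm:five}. By Theorem~\ref{thm:KS}, we either learn that $\cw(G)>k$ or obtain a $d$-expression for $G$, where $d\coloneqq2^{k+1}-1$. In one pass from the root, we compute for each disjoint union the pairs of labels that are joined by later operations. This presents $G$ as the value of a term in which every operation takes two coloured graphs, recolours each by a map $[d]\to[d]$, and adds edges between them according to their colours. If we substitute a coloured graph $H$ for a proper subterm, the value of the term becomes $H\otimes J$ for a context $J$ that does not depend on $H$.

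Order the coloured graphs, with smaller graphs first. The \emph{representative} of $H$ is the first coloured graph with the same signature. It is computable by Lemma~\ref{lem:signature}, and its size is bounded in terms of $k$ and $t$, as there are finitely many signatures. We process the proper subterms from the leaves upwards, and replace each by the representative of its value. Each value is formed from at most two representatives, so a replacement takes time $\mathcal{O}_{k,t}(1)$. By Lemma~\ref{lem:signature}, the value of the whole term stays admissible, and no replacement changes whether it has clique-width at most $k$. At the end it has bounded size, and we test it by exhaustive search.

If the answer is positive, we take a derivation of the final graph and undo the replacements in reverse order. Suppose that $H$ was replaced by $H'$, and that we have a derivation of $H'\otimes J$ of width at most $k$. By Theorem~\ref{thm:turns}, we can make its outline small in polynomial time. As $H$ has bounded size and the same signature as $H'$, exhaustive search finds a context $J_0$ of bounded size and a derivation of $H\otimes J_0$ of width at most $k$ with this outline. The construction in Lemma~\ref{lem:exchange} then gives a derivation of $H\otimes J$. After $\mathcal{O}(n)$ such steps, each on a graph with at most $n$ vertices, we have a derivation of $G$ of width at most $k$. Lemma~\ref{lem:derivation} turns it into a $k$-expression.
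\end{proof}

\end{document}
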